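\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^{d-1}}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\oP}{\mathcal P}
\newcommand{\oN}{\mathcal N}
\newcommand{\oA}{\mathcal A}
\newcommand{\Bc}{\mathscr B}
\newcommand{\Tc}{\mathscr T}
\newcommand{\Uc}{\mathscr U}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CR}{\operatorname{cr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Edgeworth expansions and LLT under optimal moments]{Edgeworth expansions with targets and Local Limit Theorems for products of random matrices under optimal moment conditions}
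\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_n$ be a proximal and strongly irreducible random walk on $\mathrm{GL}_d(\R)$. We consider the variables $\sigma(S_n,x)+u(S_nx)$, where $\sigma$ is the norm cocycle and $u$ may be singular. They include the logarithms of the coefficients of $S_n$. Under a moment of any order $p>2$, we prove an Edgeworth expansion with target functions and error $o(n^{-(p-2)/2})$. No Cram\'er or Diophantine condition is needed. In particular, the Berry-Esseen bound with targets holds under a third moment. Under a second moment, we prove the Local Limit Theorem at all scales between $e^{-\kappa\sqrt n}$ and $1$. Both results come from a spectral gap on a new function space.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and a probability measure $\mu$ on $G:=\mathrm{GL}_d(\R)$. Given independent matrices $g_1,g_2,\dots$ of law $\mu$, we write $S_n:=g_n\cdots g_1$. The growth of vectors under $S_n$ is measured by the \emph{norm cocycle}
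$$\sigma(g,x)=\sigma_g(x):=\log\frac{\|gv\|}{\|v\|},\qquad x=[v]\in\PP,$$
where the norm is Euclidean. Following Dinh, Kaufmann and Wu \cite{DKW1}, we add to it a term $u(S_nx)$, where $u$ may take infinite values. The main example is $u=\log\delta(\cdot,y)$, where $\delta([v],[w]):=|\la v,w\ra|/(\|v\|\|w\|)$. In that case, for unit vectors $v,w$ and $x=[v]$, $y=[w]$,
\begin{equation}\label{coeff}
\sigma(g,x)+\log\delta(gx,y)=\log|\la w,gv\ra|.
\end{equation}

Throughout the paper, the closed semigroup generated by the support of $\mu$ is assumed to be \emph{proximal} (one of its elements has a simple dominant eigenvalue) and \emph{strongly irreducible} (no finite union of non-zero proper subspaces is invariant). There is then a unique $\mu$-stationary probability measure $\nu$ on $\PP$. Put
$$L(g):=1+\log\max(\|g\|,\|g^{-1}\|).$$
We say that $\mu$ has a \emph{moment of order $p$} if $L\in L^p(\mu)$, and an \emph{exponential moment} if $e^{\epsilon L}\in L^1(\mu)$ for some $\epsilon>0$.

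Let $\gamma:=\lim n^{-1}\E\log\|S_n\|$ be the first Lyapunov exponent. Benoist and Quint \cite{BQ1} proved that, under a moment of order $2$, there is $\varrho>0$ such that $(\sigma(S_n,x)-n\gamma)/\sqrt n$ converges in law, for every $x$, to the Gaussian distribution with density
$$\mathfrak g(t):=\frac1{\sqrt{2\pi}\,\varrho}e^{-t^2/2\varrho^2}.$$
We study refinements of this theorem for the couple $(Y_n,S_nx)$, where
$$Y_n:=\sigma(S_n,x)+u(S_nx)-n\gamma .$$

Under an exponential moment, the Berry-Esseen bound and the Local Limit Theorem (LLT) for $u=0$ go back to Le Page \cite{LP}, see also \cite{BL,BQ2}. The coefficients were treated in \cite{DKW2,GQX1}, and general $u$ with target functions in \cite{DKW1}. Xiao, Grama and Liu \cite{XGL} found the first Edgeworth correction for the coefficients. Expansions of higher order for the cocycle are known under further hypotheses: see Fernando and P\`ene \cite{FP}, Hafouta \cite{Ha}, and the high-frequency estimates of Li \cite{Li2} for split semisimple groups.

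Less is known under polynomial moments. For the cocycle and the operator norm, Cuny, Dedecker, Merlev\`ede and Peligrad \cite{CDMP1} obtained the rate $n^{-1/2}$ under a fourth moment. Recently Cai, Shao, Xiao and Zhang \cite{CSXZ} reached the rate $O(n^{-(p-2)/2})$ under a moment of order $p\in(2,3]$, by Stein's method. Their theorem involves neither targets nor coefficients. For the coefficients, slower rates are given in \cite{CDMP2}. For $\mathrm{SL}_2(\mathbb C)$, Berry-Esseen bounds under a third moment and LLTs under a second moment were proved in \cite{DKW3}, using a Sobolev space specific to that group.

Our statements use a space $\Tc_\vartheta$ of target functions and a class $\Uc(p,\vartheta,M)$ of admissible functions, both given in Definition \ref{def}. For suitable $\vartheta$ and $M$, the first contains the H\"older functions of any prescribed exponent. The second contains $u=0$, all the functions $\log\delta(\cdot,y)$, and any prescribed class of admissible functions of \cite{DKW1}; see Lemma \ref{examples}. For $\psi:\R\to\R$, let $\|\psi\|_{BV}$ be the sum of its supremum norm and its total variation. Test functions are extended by $0$ at $\pm\infty$.

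\begin{mainthm}[Edgeworth expansion with targets]\label{A}
Assume that $\mu$ has a moment of order $p$ for some real $p>2$, and put $r:=\lfloor p\rfloor-2$. Let $0<\vartheta<1$ and $M>0$. There are $C>0$ and a sequence $\varepsilon_n\to0$ with the following property. For all $x\in\PP$, $u\in\Uc(p,\vartheta,M)$ and $\varphi\in\Tc_\vartheta$, there are polynomials $R_0=\nu(\varphi),R_1,\dots,R_r$, with $\deg R_j\le3j$ and coefficients bounded by $C\|\varphi\|_\vartheta$, such that
$$\bigg|\E\Big(\psi\Big(\frac{Y_n}{\sqrt n}\Big)\varphi(S_nx)\Big)-\sum_{j=0}^r\frac1{n^{j/2}}\int_\R\psi R_j\,\mathfrak g\dd t\bigg|\le\frac{\varepsilon_n}{n^{(p-2)/2}}\|\psi\|_{BV}\|\varphi\|_\vartheta$$
for all $n\ge1$ and all $\psi$ of bounded variation.
\end{mainthm}

For $p=3$, this gives the Berry-Esseen bound with targets of \cite[Theorem A]{DKW1} with a third moment in place of an exponential one. It also identifies the term of order $n^{-1/2}$, see \eqref{R1}. For $2<p\le3$, it extends the rate of \cite{CSXZ} to targets and coefficients, and when $p<3$ it replaces $O$ by $o$. For large $p$, the statement appears to be new even when $\mu$ has finite support, $u=0$ and $\varphi=1$. Its analogue for sums of finitely supported real i.i.d.\ variables is false. The exponent $(p-2)/2$ is optimal, see Section \ref{remarks}.

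\begin{mainthm}[Local Limit Theorem]\label{B}
Assume that $\mu$ has a moment of order $2$. Let $0<\vartheta<1$ and $M>0$. There is $\kappa>0$ such that, for every continuous compactly supported function $\Phi$ on $\R\times\PP$,
$$\frac{\sqrt{2\pi n}\,\varrho}{h}\,\E\,\Phi\Big(\frac{t+Y_n}h,S_nx\Big)-e^{-\frac{t^2}{2\varrho^2n}}\int\Phi(s,y)\dd s\dd\nu(y)\longrightarrow0$$
as $n\to\infty$, uniformly in $t\in\R$, $x\in\PP$, $u\in\Uc(2,\vartheta,M)$ and $e^{-\kappa\sqrt n}\le h\le1$.
\end{mainthm}

The case $h=1$ under an exponential moment is \cite[Theorem B]{DKW1}. To our knowledge, an LLT under a second moment was not available in general dimension, even for $u=0$ and $h=1$. Both theorems also hold for $\log\|S_n\|$, see Section \ref{remarks}. They follow from a result on the transfer operators
$$\oP_\xi f(x):=\int_Ge^{i\xi\sigma(g,x)}f(gx)\dd\mu(g),\qquad\xi\in\R .$$

\begin{mainthm}[Spectral gap]\label{C}
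Assume that $\mu$ has a moment of order $p\ge1$. There is a Banach algebra $\Bc$ of continuous functions on $\PP$, containing the Lipschitz functions, on which the operators $\oP_\xi$ are bounded and satisfy the following.
\begin{enumerate}
\item For some $\theta<1$ and all $n$, $\|\oP_0^n-\oN_0\|\le2\theta^n$, where $\oN_0f:=\nu(f)$.
\item There are bounded operators $\mathcal M_j$ such that $\oP_\xi=\sum_{0\le j\le p}(i\xi)^j\mathcal M_j+o(|\xi|^p)$ in norm as $\xi\to0$.
\item For each $\xi_0>0$ there are $c,C>0$ such that, for $|\xi|\ge\xi_0$ and $n\ge0$,
$$\|\oP_\xi^n\|\le C(1+|\xi|)\exp\Big(-\frac{cn}{\log(2+|\xi|)}\Big).$$
\end{enumerate}
\end{mainthm}

The starting point is that cross-ratios tend to $1$ exponentially fast along the walk, without any moment assumption. We prove this by the pivoting method, due to Gou\"ezel \cite{Go} in hyperbolic spaces. P\'eneau \cite{Pe1,Pe2} adapted that method to matrices and obtained moment-free contraction estimates, of which Proposition \ref{contraction} is a variant. The norm of $\Bc$ measures oscillation along coupled trajectories, as do the coupling coefficients of Cuny, Dedecker and Jan \cite{CDJ}. We compute it for a reweighted walk, which is what makes (2) hold in operator norm. For (3), we follow Dolgopyat \cite{Do} in using about $\log|\xi|$ iterates and a norm adapted to $\xi$. The required cancellation comes from stopping the walk at scale $1/|\xi|$, an idea used by Li \cite{Li1} for Fourier decay. Finally, a telescoping sum replaces the partition of unity of \cite{DKW1,DKW2}.

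\medskip\noindent\textbf{Notations.} The letters $c,C$ and the symbol $\lesssim$ refer to positive constants that may change from line to line. They may depend on $\mu$ and on fixed parameters such as $p,\vartheta,M$. The transpose of $g$ is $g^t$. We put $\dist([v],[v']):=\|v\wedge v'\|/(\|v\|\|v'\|)$. We extend the definition of $\sigma_A$ to non-zero $d\times d$ matrices $A$, allowing the value $-\infty$. Thus $\log\delta(\cdot,[w])=\sigma_{ww^t}$ when $\|w\|=1$. For $a,b\in[-\infty,\infty]$, we set $|a-b|_*:=\min(1,|a-b|)$ if both are finite, and $|a-b|_*:=1$ otherwise. Note that $|\sigma_g|\le L(g)$ and $L(gg')\le L(g)+L(g')$.

\section{Preliminary results}

\subsection{Classical facts}
For a matrix $g\ne0$, put $\tau(g):=\|\wedge^2g\|/\|g\|^2$. The singular value decomposition gives unit vectors $a_g,b_g$, which we choose measurably, such that
\begin{equation}\label{svd}
\Big\|\frac g{\|g\|}-a_gb_g^t\Big\|=\tau(g),\qquad\|gv\|\ge\|g\|\,|\la b_g,v\ra|\quad\text{for all }v .
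\end{equation}
The next result, due to Furstenberg and Guivarc'h-Raugi, needs no moment condition.

\begin{proposition}[{\cite[Part A, Chapter III]{BL}}]\label{classical}
The measure $\mu$ and its image under transposition have unique stationary probability measures $\nu$ and $\nu^*$ on $\PP$. Neither charges a hyperplane. Almost surely, $\tau(S_n)\to0$ and $[b_{S_n}]$ converges to a random point of law $\nu^*$. Moreover $[a_{S_n}]$ converges in law to $\nu$.
\end{proposition}

By compactness it follows that
\begin{equation}\label{proper}
\lim_{\epsilon\to0}\ \sup_y\ (\nu+\nu^*)\{\delta(\cdot,y)\le\epsilon\}=0 .
\end{equation}

We also use Esseen's inequality \cite[Chapter V, Theorem 2]{Pet}. Let $F$ be non-decreasing, let $H$ be differentiable and of bounded variation, and assume $F(\pm\infty)=H(\pm\infty)$. Then, for $T>0$,
\begin{equation}\label{esseen}
\|F-H\|_\infty\lesssim\int_{-T}^T\Big|\int_\R e^{i\xi t}\dd(F-H)(t)\Big|\frac{\mathrm d\xi}{|\xi|}+\frac{\|H'\|_\infty}T .
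\end{equation}
Finally, let $f$ be a smooth map from $[-1,1]$ to a Banach space, with $\|f^{(j)}\|\le\Omega\,\Xi^j$ for $j\le q+1$. Taylor's formula gives
\begin{equation}\label{taylor}
\Big\|f(\xi)-\sum_{j\le q}f^{(j)}(0)\frac{\xi^j}{j!}\Big\|\le2\Omega\min\big((\Xi|\xi|)^q,(\Xi|\xi|)^{q+1}\big).
\end{equation}

\subsection{Contraction of cross-ratios}
The \emph{cross-ratio} of four vectors is
\begin{equation}\label{cr}
\CR(v,v';w,w'):=\frac{\la w,v'\ra\la w',v\ra}{\la w,v\ra\la w',v'\ra}=1-\frac{\la w\wedge w',v\wedge v'\ra}{\la w,v\ra\la w',v'\ra}.
\end{equation}
It depends only on their directions, and $\CR(gv,gv';w,w')=\CR(v,v';g^tw,g^tw')$.

\begin{proposition}\label{contraction}
There are $\varepsilon_0,c,C>0$ with the following property. Let $\mu'$ be a probability measure on $G$ with $|\mu'(E)-\mu(E)|\le\varepsilon_0$ for all Borel sets $E$. Let $v,v',w,w'$ be non-zero vectors and $n\ge0$. Then, for $g$ outside a set of $\mu'^{*n}$-measure at most $Ce^{-cn}$, the four scalar products in $\CR(gv,gv';w,w')$ are non-zero and
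$$|\CR(gv,gv';w,w')-1|\le e^{-cn}.$$
\end{proposition}

\begin{proof}
\textbf{Step 1: blocks.} Put $\rho:=2^{-20}$. Choose $0<\epsilon<1$ such that $(\nu+\nu^*)\{\delta(\cdot,y)\le2\epsilon\}<\rho$ for all $y$. Put $\eta:=\epsilon^2$ and $\tau_0:=\eta^2/16$. By Proposition \ref{classical} and compactness of the sphere, we can fix $m$ such that, for $s$ of law $\mu^{*m}$ and every unit vector $z$, each of the events
$$|\la a_s,z\ra|<\epsilon,\qquad|\la b_s,z\ra|<\epsilon,\qquad\tau(s)>\tau_0$$
has probability at most $\rho$. Take $\varepsilon_0:=\rho/m$. For $s$ of law $\mu'^{*m}$, these probabilities are at most $2\rho$.

We may assume that $n$ is large. Conditioning on fewer than $m$ initial factors and absorbing them in $v,v'$, we may also assume $n=km$. So $g=s_k\cdots s_1$, with independent $s_j$ of law $\mu'^{*m}$.

For $i<j$, let $B_{ij}:=s_{j-1}\cdots s_{i+1}$. Call the pair $(i,j)$ \emph{good} if
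$$\tau(s_i)\le\tau_0,\qquad\tau(s_j)\le\tau_0,\qquad|\la b_{s_j},B_{ij}a_{s_i}\ra|\ge\eta\|B_{ij}\|.$$
Given $B_{ij}$, the pair fails to be good with probability at most $8\rho$. Indeed, by \eqref{svd}, $\|B_{ij}a_{s_i}\|\ge\epsilon\|B_{ij}\|$ except with probability $2\rho$, and $s_j$ is independent of this vector.

\smallskip\noindent\textbf{Step 2: a long chain of good pairs.} Go through $j=1,\dots,k$ while keeping a stack of indices, initially empty. If the stack is empty, or if its top element $i$ is such that $(i,j)$ is good, put $j$ on top. Otherwise remove $i$ and discard $j$, and say that $(i,j)$ is \emph{cancelled}. Consecutive elements of the stack always form a good pair.

Record which of the two moves is made at each step. There are at most $2^k$ records. A record determines the list of its $q$ cancelled pairs, in chronological order. These pairs are disjoint, and every index strictly inside one of them belongs to an earlier one. Fix a record, and condition on the matrices indexed by its first $t-1$ pairs. This fixes the status of those pairs and the matrix $B_{ij}$ of the $t$-th pair $(i,j)$, and leaves the law of $(s_i,s_j)$ unchanged. So the record has probability at most $(8\rho)^q$. Hence $\Pb(q\ge k/4)\le2^k(8\rho)^{k/4}\le2^{-k}$. Outside this event, the final stack has $k-2q>k/2$ elements.

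Call $j$ \emph{right-bad} if $|\la b_{s_j},z\ra|<\epsilon\|z\|$ for $z=s_{j-1}\cdots s_1v$ or $z=s_{j-1}\cdots s_1v'$. Given $s_1,\dots,s_{j-1}$, this has probability at most $4\rho$. So the probability that at least $k/8$ indices are right-bad is at most $2^k(4\rho)^{k/8}\le2^{-k}$. Define \emph{left-bad} indices similarly, using $a_{s_j}$ and the images of $w,w'$ by $(s_k\cdots s_{j+1})^t$. The same bound holds for them.

Remove elements from the bottom of the stack while they are right-bad, and from the top while they are left-bad. With probability at least $1-3\cdot2^{-k}$, we are left with indices $j_1<\dots<j_l$, where $l>k/4$, such that consecutive pairs are good, $j_1$ is not right-bad and $j_l$ is not left-bad.

\smallskip\noindent\textbf{Step 3: the estimate along the chain.} Let $T_t$ and $B_t$ be $s_{j_t}$ and $B_{j_tj_{t+1}}$, normalized to have norm $1$. Write $a_t,b_t$ for $a_{s_{j_t}},b_{s_{j_t}}$, and put $W:=T_lB_{l-1}\cdots B_1T_1$. Our cross-ratio equals $\CR(Wz,Wz';y,y')$, where $z,z'$ are the normalized images of $v,v'$ by $s_{j_1-1}\cdots s_1$, and $y,y'$ are those of $w,w'$ by $(s_k\cdots s_{j_l+1})^t$.

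Set $B_l:=I$, $b_{l+1}:=y$, $z_1:=z$, $z_{t+1}:=B_tT_tz_t$ and $\beta_t:=|\la b_t,z_t\ra|$. We have $\beta_1\ge\eta$ and $|\la b_{t+1},B_ta_t\ra|\ge\eta$ for $1\le t\le l$. Suppose that $\beta_t\ge\eta\|z_t\|/2$. Then
$$\|T_tz_t-\la b_t,z_t\ra a_t\|\le\tau_0\|z_t\|\le\eta\beta_t/8,$$
so $\beta_{t+1}\ge7\eta\beta_t/8$ and $\|z_{t+1}\|\le9\beta_t/8$. In particular $\beta_{t+1}\ge\eta\|z_{t+1}\|/2$. By induction, $|\la y,Wz\ra|=\beta_{l+1}\ge(\eta/2)^{l+1}$. The same holds for the three other scalar products. Since $\|\wedge^2W\|\le\tau_0^l$, formula \eqref{cr} gives
$$|\CR(Wz,Wz';y,y')-1|\le\tau_0^l(2/\eta)^{2l+2}=4\eta^{-2}4^{-l}.$$
As $l>k/4$, the proposition follows.
\end{proof}

\begin{corollary}\label{coupling}
There are $c,C>0$ such that, for all $\mu'$ as above, all $x,x'\in\PP$, all matrices $A\ne0$ and all $n\ge0$,
$$\int_G\Big(\dist(gx,gx')+|\sigma_A(gx)-\sigma_A(gx')|_*\Big)\dd\mu'^{*n}(g)\le Ce^{-cn}.$$
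\end{corollary}

\begin{proof}
Let $x=[v]$ and $x'=[v']$. Apply Proposition \ref{contraction} with $w'=e_1$, letting $w$ run over the non-zero rows of $A$ and of $I$. Outside a set of measure $2dCe^{-cn}$, the number $t:=\la e_1,gv'\ra/\la e_1,gv\ra$ satisfies $|\la w,gv'-tgv\ra|\le e^{-cn}|\la w,tgv\ra|$ for all these $w$, and the right-hand sides are non-zero. Hence $\|Bgv'-tBgv\|\le e^{-cn}\|tBgv\|$ for $B=A$ and $B=I$. Both terms of the integrand are then $O(e^{-cn})$.
\end{proof}

\subsection{An oscillatory integral}
The next estimate plays the role of Cram\'er's condition.

\begin{proposition}\label{cramer}
Assume that $\mu$ has a moment of order $1$. There is $c>0$ such that, for all $\xi\in\R$ and all complex Borel functions $f_1,f_2$ bounded by $1$,
$$\Big|\iint f_1(x)f_2(y)\,\delta(x,y)^{i\xi}\dd\nu(x)\dd\nu^*(y)\Big|\le1-c\min(1,\xi^2).$$
\end{proposition}

\begin{proof}
Let $X,X'$ have law $\nu$ and $W,W'$ have law $\nu^*$, all four being independent of each other and of the walk. Fix $0<\epsilon<1$ with $\nu^*\{\delta(\cdot,x)\le2\epsilon\}\le1/8$ for all $x$.

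\smallskip\noindent\textbf{Step 1: stopping at a given scale.} For $x\neq x'$, by \eqref{svd},
\begin{equation}\label{ratio}
e^{-4L(g)}\le\frac{\dist(gx,gx')}{\dist(x,x')}\le\frac{\tau(g)}{\delta(x,[b_g])\,\delta(x',[b_g])}.
\end{equation}
By Proposition \ref{classical}, $D_n:=\dist(S_nX,S_nX')$ is almost surely positive and tends to $0$.

Let $b_\infty:=\lim[b_{S_n}]$. There is $k_0$ such that, with probability at least $3/4$, we have $\tau(S_n)\le\epsilon^2/e$ and $\|\delta(\cdot,[b_{S_n}])-\delta(\cdot,b_\infty)\|_\infty\le\epsilon$ for all $n\ge k_0$. Therefore, for any $x\ne x'$,
$$\Pb\big(\dist(S_nx,S_nx')\le e^{-1}\dist(x,x')\text{ for all }n\ge k_0\big)\ge1/2 .$$
By the strong Markov property, $\log D_n$ visits a given interval $(s,s+1]$ more than $jk_0$ times with probability at most $2^{-j}$. The expected number of visits is thus at most $2k_0$.

For $0<D_*<1$, let $T$ be the first $n\ge0$ with $D_n\le D_*$. Suppose that $T=n+1$, that $D_T<e^{-K}D_*$, and that $\log(D_n/D_*)\in(j,j+1]$. Then $4L(g_{n+1})>K+j$, by \eqref{ratio}. Since $g_{n+1}$ is independent of $D_n$, summing over $n$ and $j$ gives
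$$\Pb(D_T<e^{-K}D_*)\le\Pb(D_0<e^{-K})+2k_0\sum_{j\ge0}\mu\{4L>K+j\}.$$
As $L$ is integrable, we can fix $K$, independent of $D_*$, for which this is at most $1/2$.

\smallskip\noindent\textbf{Step 2: a coupling.} Take $D_*:=\epsilon^2/(2+2|\xi|)$, and put $V:=S_T^tW$ and $V':=S_T^tW'$. For continuous $f$, the sequence $\int f(S_n^ty)\dd\nu^*(y)$ is a bounded martingale for the filtration generated by $X,X',g_1,\dots,g_n$. By optional stopping, both $V$ and $V'$ have law $\nu^*$ conditionally on $(X,X')$. So each of the couples $(X,V)$, $(X,V')$, $(X',V)$, $(X',V')$ has law $\nu\otimes\nu^*$.

Let $z,z',w,w'$ be unit vectors representing $S_TX,S_TX',W,W'$. Put $\zeta:=\la w,z\ra z'-\la w,z'\ra z$. Then $|\la w,z\ra|D_T\le\|\zeta\|\le D_T$ and
$$1-\CR(X,X';V,V')=1-\CR(z,z';w,w')=\frac{\la w',\zeta\ra}{\la w,z\ra\la w',z'\ra}.$$
Given $(z,z')$, the three inequalities $|\la w,z\ra|\ge\epsilon$, $|\la w',z'\ra|\ge\epsilon$ and $|\la w',\zeta\ra|\ge\epsilon\|\zeta\|$ all hold with probability at least $1/2$. When they hold, the last quotient has modulus between $\epsilon D_T$ and $\epsilon^{-2}D_T$. So with probability at least $1/4$,
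$$\epsilon e^{-K}D_*\le|1-\CR(X,X';V,V')|\le\frac1{2+2|\xi|}.$$
On this event, $\Delta:=\log|\CR(X,X';V,V')|$ satisfies $c\min(1,|\xi|)\le|\xi\Delta|\le1$. Hence
\begin{equation}\label{lower}
\E|1-e^{i\xi\Delta}|\ge c\min(1,|\xi|).
\end{equation}

\noindent\textbf{Step 3: conclusion.} Let $J(x,y)$ be the integrand of the statement. Multiplying $f_1$ by a constant of modulus $1$, we may assume that its integral is a non-negative number $1-\varsigma$. Then $\iint|1-J|^2\le2\varsigma$. We have
$$J(X,V')\,J(X',V)\,\overline{J(X,V)}\,\overline{J(X',V')}=te^{i\xi\Delta}\quad\text{with }0\le t\le1 .$$
Now $|1-e^{i\xi\Delta}|\le2|1-te^{i\xi\Delta}|$, and $|1-te^{i\xi\Delta}|$ is at most the sum of the four terms $|1-J|$. So $\E|1-e^{i\xi\Delta}|\le8\sqrt{2\varsigma}$. Comparing with \eqref{lower} ends the proof.
\end{proof}

\section{The Markov operator and its perturbations}\label{operators}

This section proves Theorem \ref{C}. We assume that $\mu$ has a moment of order $p\ge1$.

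\subsection{The function space}
Choose a non-decreasing function $\chi\ge1$, tending to infinity, such that $L^p\chi(L)$ is still $\mu$-integrable. Put
$$\omega:=1+\varepsilon L^p\chi(L),\qquad\widehat\mu:=\omega\mu,\qquad\theta:=e^{-c/2},$$
where $c$ is the constant of Corollary \ref{coupling}. We fix $\varepsilon>0$ so small that the mass of $\widehat\mu$ is at most $\min(2,1+\varepsilon_0,e^{c/2})$. The corollary then applies to the normalization of $\widehat\mu$. So its integral, taken against $\widehat\mu^{*n}$, is at most $C\theta^n$.

For a continuous complex function $f$ on $\PP$, define
$$[f]:=\sup_{n\ge0}\,\sup_{x,x'}\ \theta^{-n}\int_G|f(gx)-f(gx')|\dd\widehat\mu^{*n}(g),\qquad\|f\|:=\|f\|_\infty+[f].$$
Let $\Bc$ be the space of those $f$ with $\|f\|<\infty$. It is complete, because $[\,\cdot\,]$ is lower semicontinuous for uniform convergence. It is a Banach algebra, because $[f_1f_2]\le\|f_1\|_\infty[f_2]+[f_1]\|f_2\|_\infty$. By the preceding paragraph, it contains the Lipschitz functions, and
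\begin{equation}\label{norms}
\|e^{i\xi\sigma_g}\|\lesssim1+|\xi|,\qquad\|\sigma_g\|\lesssim L(g),\qquad\text{uniformly in }g\in G .
\end{equation}
Here we used $|e^{i\xi a}-e^{i\xi b}|\le(2+|\xi|)|a-b|_*$ and $|\sigma_g(x)-\sigma_g(x')|\le2L(g)|\sigma_g(x)-\sigma_g(x')|_*$.

\begin{lemma}\label{kernel}
Let $K_g(x)$ be a Borel function of $(g,x)$ with $K_g\in\Bc$, $\|K_g\|_\infty\le k_1\omega(g)$ and $[K_g]\le k_2\omega(g)$. Then $\mathcal Kf(x):=\int K_g(x)f(gx)\dd\mu(g)$ satisfies
$$\|\mathcal Kf\|_\infty\le2k_1\|f\|_\infty,\qquad[\mathcal Kf]\le\theta k_1[f]+2k_2\|f\|_\infty .$$
\end{lemma}

\begin{proof}
The continuity of $\mathcal Kf$ and the first bound are clear. For $g'\in G$,
\begin{align*}
|\mathcal Kf(g'x)-\mathcal Kf(g'x')|\le{}&k_1\int|f(gg'x)-f(gg'x')|\dd\widehat\mu(g)\\
&+\|f\|_\infty\int|K_g(g'x)-K_g(g'x')|\dd\mu(g).
\end{align*}
Integration against $\widehat\mu^{*n}(\mathrm dg')$ gives at most $k_1\theta^{n+1}[f]+2k_2\theta^n\|f\|_\infty$.
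\end{proof}

\subsection{Proof of Theorem \ref{C}}
Apply Lemma \ref{kernel} to $K_g=e^{i\xi\sigma_g}$, with $k_1=1$. Iterating, and using $\|\oP_\xi f\|_\infty\le\|f\|_\infty$, we find $C_1\ge1$ such that
\begin{equation}\label{LY}
[\oP_\xi^nf]\le\theta^n[f]+C_1(1+|\xi|)\|f\|_\infty\qquad(n\ge0).
\end{equation}

\begin{proof}[Proof of (1)]
For $\xi=0$ we can take $k_2=0$, so $[\oP_0^nf]\le\theta^n[f]$. The term $n=0$ in the definition of $[\,\cdot\,]$ bounds the oscillation. Since $\nu(\oP_0^nf)=\nu(f)$, we get $\|\oP_0^nf-\nu(f)\|_\infty\le\theta^n[f]$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $q:=\lfloor p\rfloor$. For $j\le q$, let $\mathcal M_j$ be the operator with kernel $\sigma_g^j/j!$. It is bounded, by \eqref{norms} and Lemma \ref{kernel}. For $|\xi|\le1$, the $j$-th derivative of $\xi\mapsto e^{i\xi\sigma_g}\in\Bc$ has norm $\lesssim L(g)^j$. By \eqref{taylor}, the kernel $K_g$ of $\oP_\xi-\sum_{j\le q}(i\xi)^j\mathcal M_j$ satisfies
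$$\frac{\|K_g\|}{\omega(g)}\lesssim|\xi|^p\,\frac{\min(1,|\xi|L(g))^{q+1-p}}{\chi(L(g))}.$$
Since $q+1>p$ and $\chi\to\infty$, the last fraction tends to $0$ with $\xi$, uniformly in $g$. We conclude by Lemma \ref{kernel}.
\end{proof}

\begin{proof}[Proof of (3)]
We first show that, for $m\ge1$,
\begin{equation}\label{supnorm}
\|\oP_\xi^{2m}f\|_\infty\le\Big(1-c\min(1,\xi^2)+C(1+|\xi|)\theta^m\Big)\|f\|_\infty+\theta^m[f].
\end{equation}
Let $g,g',Z,W$ be independent, with laws $\mu^{*m},\mu^{*m},\nu,\nu^*$. Fix $x_0\in\PP$. We have
$$\oP_\xi^{2m}f(x)=\E\big(e^{i\xi\sigma(g,x)}e^{i\xi\sigma(g',gx)}f(g'gx)\big).$$
Since $\mu\le\widehat\mu$, replacing $f(g'gx)$ by $f(g'x_0)$ costs at most $\theta^m[f]$. By Corollary \ref{coupling}, applied conditionally on $(g',Z)$, replacing $\sigma(g',gx)$ by $\sigma(g',gZ)$ costs at most $C(1+|\xi|)\theta^m\|f\|_\infty$. Applying \eqref{coeff} to $g'$ and to its transpose gives, almost surely,
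$$\sigma(g',gZ)=\log\delta(gZ,g'^tW)+\sigma(g'^t,W)-\log\delta(g'gZ,W).$$
By the corollary, applied conditionally on $(g,Z,W)$, we may replace $\delta(g'gZ,W)$ by $\delta(g'x_0,W)$ at the same cost. What remains has the form
$$\E\big(F_1(g)\,F_2(g',W)\,\delta(gZ,g'^tW)^{i\xi}\big),\qquad|F_1|\le1,\quad|F_2|\le\|f\|_\infty .$$
The couples $(g,Z)$ and $(g',W)$ are independent, $gZ$ has law $\nu$, and $g'^tW$ has law $\nu^*$. We may therefore replace $F_1$ and $F_2$ by their conditional expectations given $gZ$ and $g'^tW$. Proposition \ref{cramer} then gives \eqref{supnorm}.

Now let $|\xi|\ge\xi_0$. Choose $0<\eta\le1/2$ with $3\eta\le c\min(1,\xi_0^2)$, and set
$$\varsigma:=\frac\eta{C_1(1+|\xi|)},\qquad\|f\|_\xi:=\|f\|_\infty+\varsigma[f].$$
Take $m:=\lceil C_2\log(2+|\xi|)\rceil$, with a constant $C_2$ so large that $C(1+|\xi|)\theta^m\le\eta$ and $\theta^m\le\varsigma/4$. By \eqref{LY} and \eqref{supnorm},
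$$\|\oP_\xi^{2m}f\|_\xi\le(1-\eta)\|f\|_\infty+\tfrac12\varsigma[f]\le(1-\eta)\|f\|_\xi .$$
By \eqref{LY}, we also have $\|\oP_\xi^jf\|_\xi\le2\|f\|_\xi$ for all $j$. Since $\|f\|_\xi\le\|f\|\le\varsigma^{-1}\|f\|_\xi$, we get $\|\oP_\xi^n\|\le2\varsigma^{-1}(1-\eta)^{\lfloor n/2m\rfloor}$.
\end{proof}

\subsection{The leading eigenvalue}
From now on $p\ge2$ and $r:=\lfloor p\rfloor-2$. Multiplying all matrices by $e^{-\gamma}$ preserves the hypotheses and the variables $Y_n$ and $S_nx$. We may therefore \emph{assume that $\gamma=0$}.

\begin{proposition}\label{decomposition}
There are $0<\xi_0\le1$ and $\beta<1$ such that, for $|\xi|\le\xi_0$, the operator $\oP_\xi$ has a simple eigenvalue $\lambda_\xi$ with projection $\oN_\xi$, and
$$\|\oP_\xi^n-\lambda_\xi^n\oN_\xi\|\lesssim\beta^n\qquad(n\ge0).$$
Both $\lambda_\xi$ and $\oN_\xi$ have expansions at $0$ with remainder $o(|\xi|^p)$. Moreover, for some real numbers $\Lambda_j$,
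$$\log\lambda_\xi=-\frac{\varrho^2\xi^2}2+\xi^2\Lambda(\xi),\qquad\Lambda(\xi)=\sum_{j=1}^r\Lambda_j(i\xi)^j+o(|\xi|^{p-2}),\qquad|\Lambda(\xi)|\le\frac{\varrho^2}4 .$$
\end{proposition}

\begin{proof}
By Theorem \ref{C}(1), the number $1$ is a simple isolated eigenvalue of $\oP_0$, and the rest of the spectrum lies in $\{|z|\le\theta\}$. For operators close to $\oP_0$, the corresponding eigenvalue and Riesz projection are analytic functions of the operator. The resolvent formula on a circle of radius $\beta\in(\theta,1)$ gives the bound on powers. Composing with Theorem \ref{C}(2) gives the expansions.

Complex conjugation exchanges $\xi$ and $-\xi$, so the coefficients of the powers of $i\xi$ in $\log\lambda_\xi$ are real. By the Central Limit Theorem of \cite{BQ1}, $\oP_{t/\sqrt n}^n1(x)\to e^{-\varrho^2t^2/2}$ for all $t$. Hence $\lambda_{t/\sqrt n}^n\to e^{-\varrho^2t^2/2}$, which determines the terms of degree $1$ and $2$. The bound on $\Lambda$ holds after reducing $\xi_0$.
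\end{proof}

\section{Admissible functions}

\begin{definition}\label{def}\rm
Let $0<\vartheta<1$, $M>0$ and $p\ge2$. The space $\Tc_\vartheta$ consists of the real Borel functions $\varphi$ on $\PP$ such that
$$\|\varphi\|_\vartheta:=\|\varphi\|_\infty+\sup_{n\ge0}\,\sup_{x,x'}\ \vartheta^{-n}\,\E|\varphi(S_nx)-\varphi(S_nx')|<\infty .$$
The class $\Uc(p,\vartheta,M)$ consists of the Borel functions $u:\PP\to[-\infty,\infty]$ such that
$$\int|u|^{p-1}\dd\nu\le M\qquad\text{and}\qquad\E|u(S_nx)-u(S_nx')|_*\le M\vartheta^n\quad\text{for all }n,x,x'.$$
\end{definition}

Both classes increase with $\vartheta$. In the rest of the paper, $Z$ is a random point of law $\nu$, independent of the walk. Thus $S_nZ$ has law $\nu$ for all $n$.

\begin{lemma}\label{examples}
Assume that $\mu$ has a moment of order $p\ge2$.
\begin{enumerate}
\item For each $0<\alpha\le1$, there is $\vartheta<1$ such that $\|\varphi\|_\vartheta\lesssim\|\varphi\|_{\mathscr C^\alpha}$.
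\item There are $\vartheta,M$ such that $\sigma_A\in\Uc(p,\vartheta,M)$ whenever $\|A\|=1$. This covers $u=0$ and $u=\log\delta(\cdot,y)$.
\item Given $\eta_*,\alpha_*,A_*>0$, there are $\vartheta,M$ such that $\Uc(p,\vartheta,M)$ contains the class $\mathscr L(\eta_*,\alpha_*,A_*)$ of \cite{DKW1}. That class consists of the continuous $u:\PP\to[-\infty,\infty]$ with $\nu\{|u|\ge t\}\le A_*e^{-\eta_*t}$ for $t\ge0$ and, at points where $u$ is finite,
\begin{equation}\label{old}
|u(x)-u(x')|\le A_*\dist(x,x')^{\alpha_*}\big(e^{\alpha_*|u(x)|}+e^{\alpha_*|u(x')|}\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) and the second condition for (2) follow from Corollary \ref{coupling}.

We check the integrability in (2); sharper results are in \cite{Pe1}. Since $\log\delta(\cdot,[b_A])\le\sigma_A\le0$, it is enough to treat $u=\log\delta(\cdot,[w])$. For each $g\in G$, some basis vector $e_i$ satisfies $|\la g^tw,e_i\ra|\ge\|g^tw\|/\sqrt d$, so that $|u(g[e_i])|\le2L(g)+\log d$. By Corollary \ref{coupling}, except with probability $Ce^{-ck}$, we have $|u(S_kZ)-u(S_k[e_i])|_*<1$ for all $i$. Hence, for large $t$,
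$$\nu\{|u|>t\}\le Ce^{-ck}+\Pb\big(2L(S_k)>t-1-\log d\big)\lesssim e^{-ck}+k^pt^{-p}.$$
Taking $k=\lceil(p/c)\log t\rceil$ gives $\nu\{|u|>t\}\lesssim t^{-p}(\log t)^p$, uniformly in $w$. This suffices.

In (3), the integrability is clear. Let $n$ be large, $X:=S_nZ$ and $X':=S_nx$. Outside an event of exponentially small probability, $|u(X)|\le cn/4$ and $\dist(X,X')\le e^{-cn/2}$. By \eqref{old}, the ball of radius $e^{-cn/2}$ around $X$ then contains no point at which $|u-u(X)|=1$. This ball is connected, so $|u(X')|\le cn/4+1$. Now \eqref{old} gives $|u(X)-u(X')|\lesssim e^{-\alpha_*cn/4}$. We do the same for $x'$ and use the triangle inequality.
\end{proof}

\section{Edgeworth expansion}\label{edgeworth}

Fix $x\in\PP$, $u\in\Uc(p,\vartheta,M)$ and $\varphi$ with $\|\varphi\|_\vartheta\le1$. All estimates below are uniform in these data. The first subsection allows $p=2$.

\subsection{The characteristic function}
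It is convenient to evaluate $u$ and $\varphi$ along the stationary trajectory. We set
$$\widetilde Y_n:=\sigma(S_n,x)+u(S_nZ),\qquad\Psi_n(\xi):=\E\big(e^{i\xi\widetilde Y_n}\varphi(S_nZ)\big).$$
The variable $\widetilde Y_n$ is almost surely finite, $\E|\widetilde Y_n|\lesssim n$, and
\begin{equation}\label{close}
\E|Y_n-\widetilde Y_n|_*+\E|\varphi(S_nx)-\varphi(S_nZ)|\lesssim\vartheta^n .
\end{equation}

Put $F_\xi:=\varphi e^{i\xi u}$. For $k\ge1$, put $U_k:=g_k\cdots g_1Z$ and $U_k':=g_k\cdots g_2Z$, with $U_1'=Z$. Both have law $\nu$. Define
$$\Delta_0(\xi):=F_\xi(Z),\qquad\Delta_k(\xi):=F_\xi(U_k)-F_\xi(U_k'),\qquad f_k(\xi):=\E\big(\Delta_k(\xi)\,e^{i\xi\sigma_{S_k}}\big).$$
Each $f_k(\xi)$ is a function on $\PP$. We have $f_0(0)=\nu(\varphi)$ and $f_k(0)=0$ for $k\ge1$. Now write
$$F_\xi(S_nZ)=F_\xi(Z)+\sum_{k=1}^n\big(F_\xi(g_n\cdots g_{n-k+1}Z)-F_\xi(g_n\cdots g_{n-k+2}Z)\big).$$
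The $k$-th term involves only $Z$ and the last $k$ matrices. Conditioning on the first $n-k$ matrices and using the cocycle relation, we obtain
\begin{equation}\label{telescope}
\Psi_n(\xi)=\sum_{k=0}^n\big(\oP_\xi^{n-k}f_k(\xi)\big)(x).
\end{equation}

Fix $q$ with $p-2<q<r+1$; in particular $q<p-1$. For a map $f$ from $[-\xi_0,\xi_0]$ to a Banach space, let $N(f)$ be the infimum of the numbers $K$ such that
$$\Big\|f(\xi)-\sum_{j=0}^rc_j(i\xi)^j\Big\|\le K|\xi|^q\quad\text{for some coefficients with }\|c_j\|\le K .$$
This quantity is countably subadditive, and submultiplicative up to a fixed constant.

\begin{lemma}\label{fk}
We have $f_k(\xi)\in\Bc$ and $\|f_k(\xi)\|\lesssim(1+|\xi|)^2\vartheta^k$ for all $\xi$. Moreover $N(f_k)\lesssim\vartheta_1^k$, for some $\vartheta_1<1$ independent of $\xi_0\le1$.
\end{lemma}

\begin{proof}
For $k\ge1$, put
$$\Omega_k:=|\varphi(U_k)-\varphi(U_k')|+|u(U_k)-u(U_k')|_*,\qquad\Xi_k:=L(S_k)+|u(U_k)|+|u(U_k')|.$$
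Put also $\Omega_0:=1$ and $\Xi_0:=1+|u(Z)|$. Then $\Omega_k\le3$, and conditioning on $(Z,g_1)$ gives $\E\Omega_k\lesssim\vartheta^k$. Also $\Xi_k\ge1$ and $\|\Xi_k\|_{L^{p-1}}\lesssim k+1$.

Since $|\Delta_k(\xi)|\lesssim(1+|\xi|)\Omega_k$, the first assertion follows from \eqref{norms} and Fubini's theorem.

Let $|\xi|\le1$ and $j\le r+1$. On $[-\Xi_k,\Xi_k]$, the function $t\mapsto t^je^{i\xi t}$ is bounded by $\Xi_k^j$ and its derivative by $(j+1)\Xi_k^j$. Hence $|\Delta_k^{(j)}(\xi)|\lesssim\Omega_k\Xi_k^j$. By \eqref{norms} and Leibniz' rule, the $j$-th derivative of $\Delta_k(\xi)e^{i\xi\sigma_{S_k}}$ has norm $\lesssim\Omega_k\Xi_k^j$ in $\Bc$. Apply \eqref{taylor} at order $r$, use $\min(t^r,t^{r+1})\le t^q$, and take expectations. With H\"older's inequality, this gives
$$N(f_k)\lesssim\E(\Omega_k\Xi_k^q)\lesssim(k+1)^q\,\vartheta^{k(1-q/(p-1))}.\qedhere$$
\end{proof}

\begin{proposition}\label{char}
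There are real polynomials $Q_0=\nu(\varphi),Q_1,\dots,Q_r$, linear in $\varphi$, with $\deg Q_j\le j$ and bounded coefficients, for which the following holds. Put
$$\Theta_n(\xi):=e^{-\varrho^2n\xi^2/2}\sum_{j=0}^rQ_j(n\xi^2)(i\xi)^j .$$
There are $\xi_0,\kappa>0$, $\beta_1<1$ and a bounded function $\epsilon(\xi)$, tending to $0$ with $\xi$, such that
\begin{align}
|\Psi_n(\xi)-\Theta_n(\xi)|&\le\epsilon(\xi)|\xi|^{p-2}e^{-\varrho^2n\xi^2/8}+C\beta_1^n&&\text{for }|\xi|\le\xi_0,\label{low}\\
|\Psi_n(\xi)|+|\Theta_n(\xi)|&\le Ce^{-4\kappa\sqrt n}&&\text{for }\xi_0\le|\xi|\le e^{2\kappa\sqrt n}.\label{high}
\end{align}
\end{proposition}

\begin{proof}
Reduce $\xi_0$ so that $|\log\lambda_\xi|\le\frac12\log(1/\vartheta_1)$ for $|\xi|\le\xi_0$. We use the elementary bound
\begin{equation}\label{exp}
\Big|e^z-\sum_{l\le r}\frac{z^l}{l!}\Big|\le|z|^{r+1}e^{|z|}.
\end{equation}
With $z=-k\log\lambda_\xi$, it gives $N(\lambda^{-k})\lesssim(k+1)^{r+1}\vartheta_1^{-k/2}$. By Lemma \ref{fk} and Proposition \ref{decomposition}, the series
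$$\oA(\xi):=\sum_{k\ge0}\lambda_\xi^{-k}\big(\oN_\xi f_k(\xi)\big)(x)$$
converges, and $N(\oA)\lesssim1$. So $\oA(\xi)=\sum_{j\le r}\alpha_j(i\xi)^j+O(|\xi|^q)$, with bounded $\alpha_j$ and $\alpha_0=\nu(\varphi)$. The $\alpha_j$ are real because $\oA(-\xi)=\overline{\oA(\xi)}$. By \eqref{telescope}, for some $\beta_1<1$,
\begin{equation}\label{amplitude}
|\Psi_n(\xi)-\lambda_\xi^n\oA(\xi)|\lesssim\sum_{k\le n}\beta^{n-k}\vartheta_1^k+\sum_{k>n}\vartheta_1^{(n+k)/2}\lesssim\beta_1^n .
\end{equation}

With $y:=n\xi^2$, we have $\lambda_\xi^n\oA(\xi)=e^{-\varrho^2y/2}e^{y\Lambda(\xi)}\oA(\xi)$. Treat $y\ge0$ as a free parameter and apply \eqref{exp} to $z=y\Lambda(\xi)$. Note that $|\Lambda(\xi)|^{r+1}=o(|\xi|^{p-2})$, also when $r=0$. For $l\le r$, we can write
$$\Lambda(\xi)^l\oA(\xi)=\sum_{j=l}^rc_{l,j}(i\xi)^j+o(|\xi|^{p-2})$$
with bounded real coefficients $c_{l,j}$. Put $Q_j(y):=\sum_{l\le j}c_{l,j}y^l/l!$. Then
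$$\Big|e^{y\Lambda(\xi)}\oA(\xi)-\sum_{j\le r}Q_j(y)(i\xi)^j\Big|\le o(|\xi|^{p-2})\,(1+y)^{r+1}e^{\varrho^2y/4},$$
where the $o(\cdot)$ does not depend on $y$. Together with \eqref{amplitude}, this proves \eqref{low}.

For $|\xi|\ge\xi_0$, split \eqref{telescope} at $k=n/2$. We use Theorem \ref{C}(3) for $k\le n/2$, and the bound $\|\oP_\xi f\|_\infty\le\|f\|_\infty$ for $k>n/2$. By Lemma \ref{fk},
$$|\Psi_n(\xi)|\lesssim(1+|\xi|)^3\Big(e^{-cn/\log(2+|\xi|)}+\vartheta^{n/2}\Big).$$
If $|\xi|\le e^{2\kappa\sqrt n}$ and $n$ is large, this is $\lesssim e^{6\kappa\sqrt n}(e^{-c\sqrt n/3\kappa}+\vartheta^{n/2})$. For small $\kappa$ we obtain the bound on $\Psi_n$ in \eqref{high}. The bound on $\Theta_n$ follows from $|\Theta_n(\xi)|\lesssim e^{-\varrho^2n\xi^2/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $p>2$. Define real polynomials $R_j$, of degree at most $3j$, by
$$\int_\R e^{ist}R_j(t)\mathfrak g(t)\dd t=e^{-\varrho^2s^2/2}Q_j(s^2)(is)^j .$$
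They are linear in $\varphi$. Since $\|\varphi^\pm\|_\vartheta\le\|\varphi\|_\vartheta$, we may assume $\varphi\ge0$. We may also assume that $n$ is large. Put
$$F_n(t):=\E\big(\varphi(S_nZ)\mathbf 1_{\widetilde Y_n\le t}\big),\qquad H_n(t):=\sum_{j\le r}n^{-j/2}\int_{-\infty}^{t/\sqrt n}R_j(s)\mathfrak g(s)\dd s .$$
The Fourier-Stieltjes transforms of $F_n$ and $H_n$ are $\Psi_n$ and $\Theta_n$. Both functions go from $0$ to $\nu(\varphi)$, and $\|H_n'\|_\infty\lesssim1$. We apply \eqref{esseen} with $T=n^p$ and split the integral into three ranges.

For $|\xi|\le n^{-p}$, we use $|\Psi_n(\xi)-\Theta_n(\xi)|\lesssim n|\xi|$, which holds because the two functions agree at $0$ and have derivatives $O(n)$. This range contributes $O(n^{1-p})$. By \eqref{low}, the range $n^{-p}\le|\xi|\le\xi_0$ contributes at most
$$n^{-(p-2)/2}\int_{|s|\le\xi_0\sqrt n}\epsilon\Big(\frac s{\sqrt n}\Big)|s|^{p-3}e^{-\varrho^2s^2/8}\dd s+C\beta_1^n\log n .$$
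This is $o(n^{-(p-2)/2})$ by dominated convergence, since $p>2$. By \eqref{high}, the remaining range contributes $O(e^{-4\kappa\sqrt n}\log n)$. Therefore $\|F_n-H_n\|_\infty=o(n^{-(p-2)/2})$.

By \eqref{close}, except with probability $O(\vartheta^{n/2})$, the variable $Y_n$ is finite and $|Y_n-\widetilde Y_n|\le\vartheta^{n/2}$. Hence
$$F_n(t-\vartheta^{n/2})-C\vartheta^{n/2}\le\E\big(\varphi(S_nx)\mathbf 1_{-\infty<Y_n\le t}\big)\le F_n(t+\vartheta^{n/2})+C\vartheta^{n/2}.$$
Since $H_n'$ is bounded, the theorem holds for $\psi=\mathbf 1_{(-\infty,t]}$, uniformly in $t$. Taking limits and differences, it holds for the indicator of any interval.

A general $\psi$ can be written $\psi(-\infty)+\psi_1-\psi_2$, where $\psi(-\infty)$ denotes the limit and the $\psi_i$ are non-decreasing with values in $[0,\|\psi\|_{BV}]$. We have $\psi_i=\int_0^{\|\psi\|_{BV}}\mathbf 1_{\{\psi_i>s\}}\dd s$, and the sets $\{\psi_i>s\}$ are intervals. Fubini's theorem ends the proof.\qed

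\subsection{The first correction}
Let $p\ge3$, and let $\gamma_3:=-6\Lambda_1$ be the coefficient of $(i\xi)^3/6$ in $\log\lambda_\xi$. Then $Q_1(s^2)\,is=\alpha_1is+\nu(\varphi)\gamma_3(is)^3/6$, so
\begin{equation}\label{R1}
R_1(t)=\frac{\alpha_1}{\varrho^2}\,t+\nu(\varphi)\,\frac{\gamma_3}{6\varrho^6}\,(t^3-3\varrho^2t).
\end{equation}
To identify $\alpha_1$, compare \eqref{amplitude} at $\xi=n^{-3}$ with the expansion $\Psi_n(\xi)=\nu(\varphi)+i\xi\,\E(\widetilde Y_n\varphi(S_nZ))+O(n^2\xi^2)$. This shows that $\E(\widetilde Y_n\varphi(S_nZ))\to\alpha_1$. By \eqref{close} and the Cauchy-Schwarz inequality,
$$\alpha_1=\int u\varphi\dd\nu+\lim_{n\to\infty}\E\big((\sigma(S_n,x)-n\gamma)\varphi(S_nx)\big).$$

\section{Local Limit Theorem}

We now prove Theorem \ref{B}. We take $p=2$, so that $\Theta_n(\xi)=\nu(\varphi)e^{-\varrho^2n\xi^2/2}$. After increasing $\vartheta$, we may assume that $\Tc_\vartheta$ contains the Lipschitz functions. Let $\kappa$ be as in Proposition \ref{char}, and write $\widehat\psi(\xi):=\int\psi(s)e^{-is\xi}\dd s$.

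\begin{proposition}\label{product}
The conclusion of Theorem \ref{B} holds for $\Phi(s,y)=\psi(s)\varphi(y)$, where $\varphi$ is Lipschitz, $\psi$ is continuous and integrable, and $\widehat\psi$ has compact support.
\end{proposition}

\begin{proof}
Put $\Psi_n^0(\xi):=\E(e^{i\xi Y_n}\varphi(S_nx)\mathbf 1_{|Y_n|<\infty})$. By \eqref{close}, $|\Psi_n^0-\Psi_n|\lesssim(1+|\xi|)\vartheta^n$. Together with \eqref{low} and \eqref{high}, this gives
$$\int_{|\xi|\le e^{2\kappa\sqrt n}}|\Psi_n^0(\xi)-\Theta_n(\xi)|\dd\xi=o(n^{-1/2}).$$
By Fourier inversion,
$$\frac{\sqrt n}h\,\E\,\Phi\Big(\frac{t+Y_n}h,S_nx\Big)=\frac{\sqrt n}{2\pi}\int_\R\widehat\psi(h\xi)e^{it\xi}\,\Psi_n^0(\xi)\dd\xi .$$
For large $n$ and $h\ge e^{-\kappa\sqrt n}$, the factor $\widehat\psi(h\xi)$ vanishes when $|\xi|>e^{2\kappa\sqrt n}$. So we may replace $\Psi_n^0$ by $\Theta_n$, with an error $o(1)$. The right-hand side becomes
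$$\frac{\nu(\varphi)}{2\pi}\int_\R\widehat\psi\Big(\frac{hs}{\sqrt n}\Big)e^{its/\sqrt n}e^{-\varrho^2s^2/2}\dd s=\nu(\varphi)\,\widehat\psi(0)\,\mathfrak g\Big(\frac t{\sqrt n}\Big)+o(1).$$
The last error is uniform in $t$ and in $h\le1$, because $\widehat\psi$ is bounded and continuous.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{B}]
The function
$$\psi_*(s):=\frac{\sin^2s}{s^2}+\frac{\sin^2(s+1)}{(s+1)^2}$$
is integrable, has a compactly supported Fourier transform, and satisfies $\psi_*(s)\ge c/(1+s^2)$.

Let $\Phi$ be continuous with compact support. Using a Lipschitz partition of unity on $\PP$, we approximate $\Phi$ uniformly by finite sums $\sum\psi_j(s)\varphi_j(y)$, with $\varphi_j$ Lipschitz and $\psi_j$ smooth and supported in a fixed interval. Each $\psi_j$ is a limit, in the Schwartz space, of functions with compactly supported Fourier transform. So for each $\varepsilon>0$ there is a finite sum $\Phi_1$ of functions as in Proposition \ref{product} such that $|\Phi-\Phi_1|\le\varepsilon\psi_*$.

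Apply the proposition to $\Phi_1$ and to $\psi_*$. The upper limit of the supremum of the error in Theorem \ref{B} is then at most $2\varepsilon\int\psi_*$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Remarks on the operator norm and on the moment condition}\label{remarks}

The next result contains, for the Euclidean operator norm, the Berry-Esseen bound of \cite{CSXZ}. It also gives the LLT for that norm under a second moment. For comparison, the LLT of Grama, Quint and Xiao \cite{GQX2} requires an exponential moment, but allows arbitrary norms and non-proximal walks, which we do not treat.

\begin{theorem}
Theorems \ref{A} and \ref{B} remain true for $Y_n=\log\|S_n\|+u(S_nx)-n\gamma$.
\end{theorem}

\begin{proof}
Let $\mathcal X$ be the projective space of $d\times d$ matrices, on which $G$ acts by left multiplication. Put $\sigma_A([X]):=\log(\|AX\|/\|X\|)$. The embedding $[v]\mapsto[ve_1^t]$ of $\PP$ in $\mathcal X$ is equivariant and preserves $\sigma_A$.

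We claim that the estimate on $\sigma_A$ in Corollary \ref{coupling} holds on $\mathcal X$. Fix $v\ne0$ and $X\ne0$. Apply Proposition \ref{contraction} with $w'=e_1$, letting $w$ run over the non-zero rows of $A$ and $I$, and $v'$ over the non-zero columns of $X$. Consider the row vector $\ell:=e_1^tgX/\la e_1,gv\ra$. Outside a set of measure $O(e^{-cn})$, for $B=A$ and $B=I$, each entry of $BgX$ differs from the corresponding entry of the rank-one matrix $(Bgv)\ell$ by a relative error at most $e^{-cn}$. Hence $\|BgX\|=\|Bgv\|\,\|\ell\|\,(1+O(e^{-cn}))$, and $|\sigma_A(g[X])-\sigma_A(g[v])|_*\lesssim e^{-cn}$. The claim follows by the triangle inequality.

Define $\Bc$ and $\oP_\xi$ on $\mathcal X$ by the same formulas. The proofs of Theorem \ref{C}(1)--(3) and Proposition \ref{decomposition} use only this estimate, the stationarity of $\nu$, Proposition \ref{cramer}, and the Central Limit Theorem at one point of $\PP$. So they apply unchanged, with $x_0$ and $Z$ still in $\PP$. Now put $\widetilde Y_n:=\sigma(S_n,[I])+u(S_nZ)=\log\|S_n\|+u(S_nZ)$. Estimate \eqref{close} still holds, and so does \eqref{telescope}, with evaluation at $[I]$. The rest of the two proofs is identical.
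\end{proof}

Finally, the exponent in Theorem \ref{A} cannot be increased. Let $q>p>2$. Take $g_j=e^{\zeta_j}g_j'$, where the $g_j'$ have a finitely supported law satisfying our standing hypotheses, the $\zeta_j$ satisfy $\Pb(\zeta_j>t)=t^{-q}$ for $t\ge1$, and all these variables are independent. Then $\mu$ has a moment of order $p$. Take $u=0$, $\varphi=1$ and $y:=n^{1/2+\epsilon}$ with $\epsilon>0$. For $i\le n$, consider the event
$$\{\zeta_i>3y\}\cap\{\zeta_j\le3y\text{ for all }j\le n,\ j\ne i\}\cap\{|Y_n-\zeta_i|\le y\}.$$
These events are disjoint, and each implies $Y_n>y$. The last two conditions are independent of $\zeta_i$. Their probability tends to $1$, by the Central Limit Theorem and because $ny^{-q}\to0$. Therefore, for large $n$,
$$\Pb(Y_n/\sqrt n>n^\epsilon)\ge c\,n^{-(q-2)/2-q\epsilon}.$$
On the other hand, any finite expansion of the form in Theorem \ref{A} gives to $(n^\epsilon,\infty)$ a mass smaller than every power of $n$. Since $q-p$ and $\epsilon$ can be arbitrarily small, no exponent larger than $(p-2)/2$ is valid for all $\mu$ with a moment of order $p$.

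\end{document}
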